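\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\Hn{\mathbb{H}^n}
\def\m{\mathfrak{m}}
\def\bo{\mathfrak{b}}
\def\Rc{\mathcal{R}}
\def\Ac{\mathcal{A}}
\def\U{\mathbb{U}}
\def\d{\partial}
\def\e{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[A positive mass theorem for boosts]{A positive mass theorem for boosts: non-compact horizons and the holographic Bekenstein bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in an asymptotically hyperbolic manifold of any dimension $n\geq 3$ with scalar curvature at least $-n(n-1)$, the renormalized least area spanning a round sphere at infinity is bounded by the boost energy of the ball it encloses. The difference grows with the ball and is convex along families of tangent balls. It vanishes only if a minimizing hypersurface cuts off a hyperbolic half-space. This establishes, for time-symmetric data, the positive energy theorems predicted by Lashkari, Lin, Ooguri, Stoica and Van Raamsdonk from the properties of relative entropy. The proof identifies the derivative of the difference with the mass of a manifold with a non-compact boundary.
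\end{abstract}

\maketitle

\section{Introduction and statements of the results}\label{int}

Let $(M^n,g)$, $n\geq 3$, be a complete, connected, oriented Riemannian manifold whose boundary $\Sigma$ may be empty, compact or non-compact. We write $\Rc_g=R_g+n(n-1)$, where $R_g$ is the scalar curvature, and $H_g=\dv_g\eta$, where $\eta$ is the outward unit normal of $\Sigma$. By the {\em energy conditions} we mean $\Rc_g\geq 0$ and $H_g\geq 0$.

Let $(\Hn,b)$ be hyperbolic space, $r$ the distance to a fixed origin, and $B_r$ and $S_r$ the corresponding balls and spheres. A {\em potential} is a solution of $\nabla^2V=Vb$. Potentials form an $(n+1)$-dimensional space with the Lorentz product $\langle V,V'\rangle=b(\nabla V,\nabla V')-VV'$, and the positive ones form its future causal cone. If $\langle V,V\rangle=1$ then $V=\sinh s$, where $s$ is the signed distance to the hyperplane $P_V=\{V=0\}$. This hyperplane bounds the half-space $D_V=\{V\geq 0\}$.

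Let $D$ be either $\Hn$ or a closed half-space. We call $(M,g)$ {\em asymptotically hyperbolic with model $D$} if the complement of a compact set is identified with $D\setminus B_{r_0}$ in such a way that $h=g-b$ satisfies, for some $\tau>n/2$,
\begin{equation}\label{decay}
|\nabla^kh|=O(e^{-\tau r})\ \text{ for all }k\geq 0,\qquad e^r\Rc_g\in L^1(M),\qquad e^rH_g\in L^1(\Sigma).
\end{equation}
We denote by $M_r$ the compact region cut off by $S_r$ and we set, with all operations taken with respect to $b$,
\[
\U(V)=V(\dv h-d\tr h)+(\tr h)\,dV-h(\nabla V,\cdot).
\]
If $U$ is a potential whose normal derivative vanishes on $\d D$, the {\em mass} in the direction $U$ is
\begin{equation}\label{mass}
\m_M(U)=\lim_{r\to\infty}\left\{\int_{S_r\cap D}\U(U)(\d_r)-\int_{S_r\cap\d D}U\,h(\eta,\vartheta)\right\},
\end{equation}
where $\vartheta$ is the outward co-normal of $B_r\cap \d D$. For $D=\Hn$ this is the mass of Wang and Chru\'sciel-Herzlich (\cite{Wan,CH}). Almaraz, Barbosa and de Lima (\cite{ABL}) proved a positive mass theorem for the asymptotically flat version of (\ref{mass}), and Almaraz and de Lima (\cite{AL}) treated the hyperbolic version on spin manifolds. Later developments include Penrose inequalities for compact horizons (\cite{EK}) and manifolds with arbitrary ends (\cite{Li}).

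These theorems leave out one potential of the half-space, namely the one which vanishes on its boundary. That potential generates a boost of anti-de Sitter space, for which the boundary is a horizon of infinite area. The associated invariant involves this area.

\begin{definition}\label{defboost}
A potential $V$ is {\em admissible} if $\langle V,V\rangle=1$ and $D_V\subset D$. Let $\Ac_r(V)$ be the least area of $\d E\cap M_r$ among the sets $E\subset M$ which coincide with $D_V$ outside $M_r$; the part of $\d E$ lying on $\Sigma$ is counted. The {\em boost mass} of $V$ is
\begin{equation}\label{boost}
\bo_M(V)=\lim_{r\to\infty}\left\{\int_{S_r\cap D_V}\U(V)(\d_r)-2\big(\Ac_r(V)-|P_V\cap B_r|_b\big)\right\}.
\end{equation}
\end{definition}

We show in Section \ref{geo} that the limit exists. Under the Ryu-Takayanagi correspondence (\cite{RT}), $\bo_M(V)$ is a multiple of the relative entropy, with respect to the vacuum, of a state restricted to the ball at infinity of $D_V$ (\cite{BCHM}). Relative entropy is nonnegative, which is Casini's form of the Bekenstein bound (\cite{Ca}), and it increases with the region. On these grounds Lashkari, Lin, Ooguri, Stoica and Van Raamsdonk (\cite{LLOSV}) predicted a positive energy theorem for each ball. For time-symmetric data, with the energy conditions replacing the existence of a dual field theory, their prediction takes the following form.

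\begin{conjecture}\label{conj}
If $(M,g)$ is asymptotically hyperbolic and satisfies the energy conditions, then $0\leq \bo_M(V')\leq\bo_M(V)$ for all admissible $V,V'$ with $D_{V'}\subset D_V$.
\end{conjecture}

These inequalities have been examined in examples and to first and second order around hyperbolic space (\cite{BCHM,LMOS,LV}). A related area bound for static three-dimensional data was derived from inverse mean curvature flow in \cite{FW}. Inequalities for null deformations of the ball were derived in \cite{KL} from the nesting of extremal surfaces in a spacetime. We know of no previous proof of the conjecture for general data in any dimension $n\geq 3$. Our main result proves it, together with two refinements.

\begin{theorem}\label{main}
Let $(M^n,g)$, $n\geq 3$, be asymptotically hyperbolic and satisfy the energy conditions.
\begin{itemize}
\item[(a)] Conjecture \ref{conj} holds.
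\item[(b)] If $U$ is a positive potential with $\langle U,U\rangle=\langle U,V\rangle=0$, then $t\mapsto\bo_M(V+tU)$ is convex on the interval where $V+tU$ is admissible.
\item[(c)] If $\bo_M(V)=0$, then $V$ has a wedge isometric to a hyperbolic half-space.
\end{itemize}
\end{theorem}

A {\em wedge} for $V$ is a region asymptotic to $D_V$ whose boundary minimizes area; see Definition \ref{defwedge}. The half-spaces in (b) are tangent at a point at infinity, and (b) is an integrated, geometric form of the lower bound for the energy density proposed by Wall (\cite{Wal}).

When $M$ itself is a wedge we obtain a sharp inequality of Penrose type for a non-compact horizon.

\begin{corollary}\label{cor1}
Let $(M,g)$ be as in Theorem \ref{main} with model $D_V$, and suppose that $\Sigma$ minimizes area in the sense that $M$ is a wedge for $V$. Then
\[
\lim_{r\to\infty}\left\{\int_{S_r\cap D_V}\U(V)(\d_r)-2\big(|\Sigma\cap M_r|_g-|P_V\cap B_r|_b\big)\right\}\geq 0.
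\]
If $M$ is the only wedge, equality forces it to be a hyperbolic half-space.
\end{corollary}

Next suppose that $D=\Hn$ and that $h=(\sinh r)^{2-n}\kappa+o(e^{-nr})$ in $C^1$, where $\kappa$ is a symmetric tensor on the unit sphere. If the ball $B\subset \mathbb S^{n-1}$ at infinity of $D_V$ is $\{\theta\leq\theta_0\}$ in polar coordinates, then $V/\sinh r\to(\cos\theta-\cos\theta_0)/\sin\theta_0$. Also, $\U(V)(\d_r)=nV\tr h+o(e^{(1-n)r})$. Thus Theorem \ref{main} gives the Bekenstein bound in its usual form.

\begin{corollary}\label{cor2}
In this situation, under the energy conditions, the energy density $\varepsilon=\frac{n}{16\pi}\tr\kappa$ satisfies
\[
\frac14\lim_{r\to\infty}\big(\Ac_r(V)-|P_V\cap B_r|_b\big)\leq 2\pi\int_B\frac{\cos\theta-\cos\theta_0}{\sin\theta_0}\,\varepsilon.
\]
If equality holds for one ball, then that ball has a wedge isometric to a hyperbolic half-space.
\end{corollary}

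The proof rests on the observation that a wedge is itself a manifold with a non-compact minimal boundary, and that its mass (\ref{mass}) is the derivative of the boost mass (Proposition \ref{propvar}). Monotonicity therefore follows from a positive mass theorem for wedges. We prove one, with no spin assumption, by adapting the doubling argument of \cite{ABL}, after smoothing the singularities which may occur if $n\geq 8$. Convexity comes from an inequality which improves itself under repeated doubling. Rigidity comes from a continuity argument which never meets a singular minimizer.

Some of these ideas have precedents. The first variation of renormalized area was computed in \cite{AM}. In the physics literature, the derivative of relative entropy is related to a least energy among extensions in \cite{Wal,CF}, and data are glued across extremal surfaces in \cite{EW,BCRS}.

\begin{remark}{\rm
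The only positivity result we quote is the hyperbolic positive mass theorem without boundary (Theorem \ref{pmt}). If $M$ is spin, in particular if $n=3$, its classical spin version suffices. In general we rely on the recent proofs cited there. We do not treat the covariant prediction of \cite{LLOSV}, which concerns extremal surfaces in spacetimes without time symmetry.}
\end{remark}

Section \ref{geo} establishes the basic properties of the boost mass, and Section \ref{var} computes its variation. Section \ref{half} contains the positive mass theorem for half-spaces. Theorem \ref{main} is proved in Section \ref{proof}, and the smoothing of wedges is carried out in the appendix.

\section{The boost mass as a geometric invariant}\label{geo}

Decreasing $\tau$, we assume that $n/2<\tau<n-1$. We cut off $h$ so that $\hat g=b+h$ is a metric on all of $D$ which agrees with $g$ near infinity. Let $R'(h)$ and $H'(h)$ be the linearizations at $b$ of the scalar curvature and of the mean curvature of a hyperplane. Near infinity,
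\begin{equation}\label{lin}
R'(h)=\Rc_g+O(e^{-2\tau r}),\qquad H'(h)=H_g+O(e^{-2\tau r}).
\end{equation}
We have $\dv\U(V)=VR'(h)$ and $2H'(h)=(d\tr h-\dv h)(\eta)-\dv_{\d D}h(\eta,\cdot)$. The divergence theorem thus turns (\ref{mass}) into the absolutely convergent expression
\begin{equation}\label{massbulk}
\m_M(U)=\int_DUR'(h)+2\int_{\d D}UH'(h).
\end{equation}

Let $V$ be admissible and write $P=P_V$. A {\em competitor} for $V$ is a set $E\subset M$ of locally finite perimeter which equals $D_V$ near infinity. Perimeters are computed in $M$ enlarged by an exterior collar; see \cite{Mag,Si} for the standard facts about minimizers used below. The {\em relative area} of $E$ is
\[
\alpha(E)=|\d E\cap M_r|_g-|P\cap B_r|_{\hat g},\qquad r\text{ large}.
\]
Let $q=dA_{\hat g}/dA_b-1-\frac12\tr_Ph=O(e^{-2\tau r})$ be the Taylor remainder of the area element of $P$. Since $\U(V)(\nabla V)=\tr_Ph$ along $P$, the bracket in (\ref{boost}) equals
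\begin{equation}\label{bracket}
\int_{D_V\cap B_r}VR'(h)-2\int_{P\cap B_r}q-2\inf\{\alpha(E);\ E=D_V\text{ outside }M_r\}.
\end{equation}

It will be convenient to add a volume term. Let $\psi\geq0$ be a smooth function on $M$ which is $O(e^{-2nr})$ together with its derivatives. We set $J(E)=\alpha(E)-\int_E\psi$ and
\begin{equation}\label{boostbulk}
\bo^\psi_M(V)=I(V)-2\inf_EJ(E),\qquad I(V)=\int_{D_V}VR'(h)-2\int_Pq,
\end{equation}
where $E$ ranges over all competitors. By (\ref{bracket}), $\bo^0_M=\bo_M$. Changing $\psi$ changes $\bo_M^\psi$ by at most twice the $L^1$ norm of the difference. Note also that (\ref{massbulk}) and (\ref{boostbulk}) do not involve the origin. We still have to see that the infimum is finite.

We use the following calibration principle, a consequence of the divergence theorem. Let $\varphi$ have no critical points in the region concerned and let $X=\nabla\varphi/|\nabla\varphi|$ with respect to $g$. Provided that $\Omega$ is bounded,
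\begin{equation}\label{calib}
\begin{aligned}
&\text{adding }\Omega=\{\varphi\geq\lambda\}\setminus E\text{ to $E$ increases }|\d E|\text{ by at most }-\textstyle\int_\Omega\dv X,\\
&\text{deleting }\Omega=E\cap\{\varphi<\lambda\}\text{ increases }|\d E|\text{ by at most }\textstyle\int_\Omega\dv X.
\end{aligned}
\end{equation}

Write $b=ds^2+\cosh^2s\,b_P$, and let $\varrho$ be the distance in $P$ to the point closest to the origin. Then $e^r$ is comparable to $\cosh s\cosh\varrho$.

\begin{lemma}\label{barrier}
For $1\leq\sigma\leq\tau$ let $f_\sigma=V\cosh^\sigma\varrho$ and $X=\nabla f_\sigma/|\nabla f_\sigma|$. There is $\Lambda_0$ such that $\pm\dv X>\psi$ wherever $\pm f_\sigma\geq\Lambda_0$. It depends only on the decay bounds for $h$ and $\psi$, and it is locally uniform in $V$.
\end{lemma}

\begin{proof}
By symmetry we consider $s>0$. With $\tan\theta=\sinh s$ we have $b=\cos^{-2}\theta\,(d\theta^2+b_P)$. A level set of $f_\sigma$ is a radial graph $\theta(\varrho)$ with
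\[
\theta'=-\sigma\tanh\varrho\,\sin\theta\cos\theta,\qquad \theta''\leq\sigma^2\sin\theta\cos\theta.
\]
Its second fundamental form is uniformly bounded. If $\omega=(1+\theta'^2)^{1/2}$, its mean curvature for $b$ is
\[
\frac{\cos\theta}{\omega}\Big((n-1)\tan\theta-\frac{\theta''}{\omega^2}-(n-2)\theta'\coth\varrho\Big)
\geq\frac{\sin\theta}{\omega}\Big(n-1+\sigma(n-2-\sigma)\cos^2\theta\Big).
\]
This is at least $c\tanh s$, because $n-1+\sigma(n-2-\sigma)=(n-1-\sigma)(\sigma+1)>0$. Both $\psi$ and the error made in passing from $b$ to $g$ are bounded by $Ce^{-\tau r}\leq C'\tanh s/f_\sigma$. The lemma follows.
\end{proof}

We say that $E$ is {\em $\Lambda$-confined} if it contains $\{f_\tau\geq\Lambda\}$ and misses $\{f_\tau<-\Lambda\}$. We take $\Lambda_0$ so large that these two sets lie in the region where $g=\hat g$ for $\Lambda\geq\Lambda_0$. By (\ref{calib}) and Lemma \ref{barrier}, every competitor can be made $\Lambda_0$-confined without increasing $J$.

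\begin{proposition}\label{inv}
\begin{itemize}
\item[(a)] $\bo^\psi_M(V)$ is finite and continuous in $V$.
\item[(b)] Suppose that $g_j\to g$ locally uniformly. Suppose also that, outside a fixed compact set, $g_j\to g$ in $C^2_{loc}$, the bounds in (\ref{decay}) are uniform for $k\leq2$, and the integrals there have uniformly small tails. Then $\bo^\psi(V)$ and $\m(U)$ converge.
\item[(c)] Let $\xi$ be a vector field tangent to $\d D$ which is $O(e^{-\tau r})$ together with its derivatives. Composing the chart at infinity with $\Phi=\exp_b\xi$ does not change $\bo^\psi_M$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $E$ be a $\Lambda_0$-confined competitor. For large $L$ put $w=\Lambda_0\chi(\varrho-L)\cosh^{-\tau}\varrho$, where $\chi$ is a cutoff function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Add $\{V\geq w\}$ to $E$ and delete $\{V<-w\}$. The new set equals $D_V$ outside $M_{L+C}$.

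The changes take place in $\{\varrho\geq L,\ |f_\tau|\leq\Lambda_0\}$. This region has thickness $O(e^{-\tau\varrho})$, and in it the level sets of $V\mp w$ have mean curvature $O(e^{-\tau\varrho})$. By (\ref{calib}), $J$ increases by at most
\[
C\int_L^\infty e^{(n-2-2\tau)\varrho}d\varrho\leq Ce^{-2L}.
\]
So the infimum of $J$ over the sets equal to $D_V$ outside $M_r$ is within $Ce^{-2r}$ of the full infimum, with $C$ as uniform as $\Lambda_0$.

For fixed $r$ this restricted infimum is finite and continuous under uniform convergence of metrics. It is also continuous in $V$, since replacing $D_V$ by $D_{V'}$ outside $M_r$ costs at most the area of $(D_V\triangle D_{V'})\cap S_r$. By (\ref{lin}), the integrals in (\ref{massbulk}) and (\ref{boostbulk}) have uniformly small tails. This proves (a) and (b).

For (c) we may assume that $\xi$ vanishes on a large ball. The maps $\Phi_j=\exp_b(\chi(r-j)\xi)$ are compactly supported diffeomorphisms of $M$, so pulling back $g$ and $\psi$ by them does not change $\bo^\psi$. Now $\Phi_j^*g\to\Phi^*g$ in the sense of (b), and $\psi\circ\Phi_j\to\psi\circ\Phi$ in $L^1$.
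\end{proof}

Up to isometries of $b$, changes of chart have the form considered in (c) (\cite{CH,AL}). Only (c) itself is used below.

\section{The variational approach to the mass}\label{var}

An admissible $V$ is called {\em interior} if $D=\Hn$ or if $P_V$ is at positive distance from $\d D$. This is an open condition, and it implies that the distance to $\d D$ tends to infinity along $P_V$.

\begin{definition}\label{defwedge}
A {\em $\psi$-wedge} for $V$ is a set $E\subset M$ which is $\Lambda$-confined for some $\Lambda$ and minimizes $|\d E|-\int_E\psi$ under compactly supported modifications inside $M$. A {\em wedge} is a $0$-wedge.
\end{definition}

The next result is a variant of Anderson's solution of the asymptotic Plateau problem (\cite{An}).

\begin{proposition}\label{exist}
Every admissible $V$ has a $\psi$-wedge, and every $\psi$-wedge $E$ is $\Lambda_0$-confined. If $V$ is interior then, after a change of chart as in Proposition \ref{inv}(c), $E$ equals $D_V$ near infinity.
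\end{proposition}

\begin{proof}
Minimize $J$ among the sets equal to $D_V$ outside $M_r$. The minimizers may be taken $\Lambda_0$-confined, and a subsequence converges to a $\psi$-wedge as $r\to\infty$.

If $E$ is any $\psi$-wedge and $1\leq\sigma<\tau$, the sets $\{f_\sigma\geq\Lambda_0\}\setminus E$ and $E\cap\{f_\sigma<-\Lambda_0\}$ are bounded. They are therefore null by (\ref{calib}) and Lemma \ref{barrier}. Let $\sigma\to\tau$.

Now let $V$ be interior. A unit ball centered at a distant point of $P_V$ misses $\Sigma$, and in it $E$ agrees with $D_V$ outside a slab of thickness $O(e^{-\tau r})$. By the De Giorgi-Allard theorem, $\d E$ is a graph $s=w$ over $P_V$ near infinity, with small $C^{1,\gamma}$ norm. The graph has mean curvature $\psi$, while that of $P_V$ is $O(e^{-\tau r})$. Schauder estimates give $|\nabla^kw|=O(e^{-\tau r})$ for all $k$. We take for $\xi$ the field $w\,\d_s$, cut off to $\{|s|<1\}$ and to large $\varrho$.
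\end{proof}

We call such a chart {\em adapted} to $E$. In it $E$ is a competitor, so it attains the infimum in (\ref{boostbulk}). Moreover, the end of $E$ satisfies (\ref{decay}) with model $D_V$. Hence $\m_E(U)$ is defined whenever $\langle U,V\rangle=0$, even if $\d E$ has singularities in a compact set.

\begin{proposition}\label{propvar}
Let $V$ be interior and let $E$ be a $\psi$-wedge for $V$. Let $V_t$ be a smooth curve of admissible potentials with $V_0=V$ and $\dot V_0=U$. Then
\[
\bo^\psi_M(V_t)\geq\bo^\psi_M(V)+t\,\m_E(U)+o(t).
\]
\end{proposition}

\begin{proof}
By Proposition \ref{inv}(c) we may work in an adapted chart. Fix $r_1$ so that $g=\hat g$ and $E=D_V$ outside $M_{r_1-1}$. For small $t$ let $E_t$ be a smooth deformation of $E$ which equals $E$ in $M_{r_1}$ and $D_{V_t}$ outside $M_{r_1+1}$. Then $\bo^\psi_M(V_t)\geq I(V_t)-2J(E_t)$, with equality at $t=0$. We differentiate the right-hand side at $t=0$.

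First, dominated convergence gives
\begin{equation}\label{d1}
\frac{d}{dt}\int_{D_{V_t}}V_tR'(h)=\int_{D_V}UR'(h).
\end{equation}

Choose a smooth path of isometries $\phi_t$ of $b$, starting at the identity, with $V_t\circ\phi_t=V$. Its velocity $Y$ satisfies $|Y|+|\nabla Y|\leq Ce^r$. Along $P=P_V$ we have $b(Y,\eta)=U$, where $\eta=-\nabla V$. Let $\hat H$, $\hat\eta$ and $\hat\vartheta$ be the mean curvature, outward normal and co-normal of $P\cap B_r$ for $\hat g$. Since $\hat H=\psi$ outside $B_{r_1}$, the integral
\[
T=\int_P\hat H\,\hat g(Y,\hat\eta)\,dA_{\hat g}
\]
converges. In the first variation of $\alpha(E_t)$ the boundary terms cancel, because $\d E_t$ and $P_{V_t}$ coincide outside $M_{r_1+1}$. As $\d E$ has mean curvature $\psi$ wherever it is moved, we get
\begin{equation}\label{d2}
\frac{d}{dt}J(E_t)=-T.
\end{equation}

Finally, view $q$ as a function of a point and a tangent hyperplane. Its derivative along $\phi_t$ is $O(e^{(1-2\tau)r})$, which is integrable on $P$. So we may differentiate $\int_{\phi_t(P)}q$ under the integral sign. The contribution of $P\cap B_r$ is the Taylor remainder, after the terms of order zero and one in $h$, of
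\[
\frac{d}{dt}|\phi_t(P\cap B_r)|_{\hat g}=\int_{P\cap B_r}\hat H\,\hat g(Y,\hat\eta)\,dA_{\hat g}+\int_{P\cap S_r}\hat g(Y,\hat\vartheta)\,d\sigma_{\hat g}.
\]
The first integral has no term of order zero, and its linear term is $\int UH'(h)$. The remainder of the second is $O(e^{(n-1-2\tau)r})$. Hence
\begin{equation}\label{d3}
\frac{d}{dt}\int_{P_{V_t}}q=T-\int_PUH'(h).
\end{equation}
When (\ref{d1})--(\ref{d3}) are combined, $T$ cancels and we are left with (\ref{massbulk}).
\end{proof}

To estimate $\m_E$ we replace $E$ by a smooth domain with the same end. The following is proved in Appendix \ref{app}.

\begin{proposition}\label{smooth}
Assume that $\psi>0$ on $M$ and $H_g>0$ on $\Sigma$. Let $E$ be a $\psi$-wedge for an interior $V$, and let $\e>0$. Then there is a smooth connected domain $W\subset E$ which equals $E$ near infinity, has boundary of positive mean curvature, and satisfies $\alpha(W)\leq\alpha(E)+\e$ in an adapted chart.
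\end{proposition}

\section{The mass of a half-space}\label{half}

We quote the following result. It is due to \cite{Wan,CH} in the spin case; for the general case see \cite{CD,HKLZ}, the latter building on \cite{BW} in high dimensions. The density theorem of \cite{DS} allows one to pass between the usual asymptotic conditions.

\begin{theorem}\label{pmt}
If $(N^n,g)$, $n\geq3$, is asymptotically hyperbolic with model $\Hn$, has no boundary and satisfies $\Rc_g\geq0$, then $\m_N(U)\geq0$ for every positive potential $U$.
\end{theorem}

From it we deduce the next theorem, which was proved in \cite{AL} for spin manifolds. The plan of the proof is that of \cite[Section 4]{ABL}.

\begin{theorem}\label{halfpmt}
Let $(W,g)$ be asymptotically hyperbolic with model $D_V$ and satisfy the energy conditions. Then $\m_W(U)\geq0$ for every positive potential $U$ with $\langle U,V\rangle=0$. If equality holds for some such $U$ with $\langle U,U\rangle<0$, then $W$ is a hyperbolic half-space.
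\end{theorem}

Let $C^{k,\gamma}_\sigma=(\cosh r)^{-\sigma}C^{k,\gamma}$, where $r$ is extended smoothly to the whole manifold.

\begin{lemma}\label{iso}
On an asymptotically hyperbolic manifold, for $0<\sigma<n$, the map $v\mapsto(-\Delta v+nv,\d_\eta v)$ is an isomorphism from $C^{k+2,\gamma}_\sigma(M)$ to $C^{k,\gamma}_\sigma(M)\times C^{k+1,\gamma}_\sigma(\Sigma)$.
\end{lemma}

\begin{proof}
We have $(-\Delta_b+n)\cosh^{-\sigma}r\geq(n-\sigma)(\sigma+1)\cosh^{-\sigma}r$. If $D$ is a half-space, place the origin on $\d D$, let $s$ be the distance to $\d D$, and put $\beta=(1-\e\tanh s)\cosh^{-\sigma}r$ with $\e>0$ small. If $D=\Hn$, omit the first factor. Near infinity, both $-\Delta\beta+n\beta$ and $\d_\eta\beta$ are at least $ce^{-\sigma r}$.

For compactly supported data the Lax-Milgram theorem gives a solution. It tends to zero at infinity, so it is $O(\beta)$ by the maximum principle. Adding such a solution to an extension of $\beta$, we can make the two inequalities hold everywhere. The maximum principle and Schauder estimates then bound $v$ in terms of the data, and general data are reached by exhaustion.
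\end{proof}

Put $a=\frac{4(n-1)}{n-2}$ and $p=\frac{n+2}{n-2}$. Suppose that $u=1+v>0$ solves
\begin{equation}\label{system}
a(-\Delta_gv+nv)+fu=0\ \text{ in }M,\qquad \tfrac a2\,\d_\eta v+\bar fu=0\ \text{ on }\Sigma.
\end{equation}
Then $\tilde g=u^{4/(n-2)}g$ satisfies
\begin{equation}\label{conf}
u^p\Rc_{\tilde g}=(\Rc_g-f)u+n(n-1)(u^p-1-pv),\qquad H_{\tilde g}=u^{-\frac2{n-2}}(H_g-\bar f).
\end{equation}
The term $u^p-1-pv$ is nonnegative and $O(v^2)$. By Lemma \ref{iso}, (\ref{system}) has a small solution in $C^{2,\gamma}_\sigma$ whenever $f$ and $\bar f$ are small in the corresponding weighted norms. This is uniform for metrics close to a given one.

\begin{proposition}\label{double}
Let $(W,g)$ be as in Theorem \ref{halfpmt}. Changing finitely many given values $\m_W(U)$ and $\bo_W(V')$ arbitrarily little, we can modify $g$ so that the double of $W$ along its boundary is smooth and satisfies the hypotheses of Theorem \ref{pmt}.
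\end{proposition}

\begin{proof}
Fix $n/2<\sigma<\tau$. With $\chi_j=\chi(r-j)$, let $g_j=\chi_jg+(1-\chi_j)b$. Solve (\ref{system}) for $g_j$ with
\[
f=\Rc_{g_j}-\chi_j\Rc_g,\qquad \bar f=H_{g_j}-\chi_jH_g.
\]
These data tend to zero in the norms of weight $\sigma$. By (\ref{conf}) the resulting metrics satisfy the energy conditions and converge to $g$ as in Proposition \ref{inv}(b), with decay rate $\sigma$. Near infinity each has the form $u^{4/(n-2)}b$ with $\Delta_bv=nv$ and $\d_\eta v=0$. So we may assume that the double is smooth outside a compact set.

We remove the remaining corner in the spirit of \cite{Mi,BQ}. In Fermi coordinates the doubled metric is $dt^2+\gamma_t+|t|\beta_t$, where $\gamma_t$ and $\beta_t$ are smooth and even in $t$, $\beta_t$ vanishes near infinity, and $\tr\beta_0=-2H_g$. Replace $|t|$ by $\zeta_\delta(t)=\delta\zeta(t/\delta)$, where $\zeta$ is smooth, even, convex and equal to $|t|$ for $|t|\geq1$. The new metrics $g_\delta$ are smooth, uniformly Lipschitz, and converge uniformly as $\delta\to0$. Where they differ from $g$,
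\[
R_{g_\delta}=\zeta_\delta''\,(2H_g+O(\delta))+O(1)\geq-C.
\]

Choose smooth reflection invariant functions $f_\delta\leq\min\{\Rc_{g_\delta},0\}$ which are uniformly bounded, vanish outside a fixed compact set, and tend to zero in $L^1$. By the Sobolev inequality, the first equation in (\ref{system}) for $g_\delta$ and $f_\delta$ is coercive on the double when $\delta$ is small. Its solution is reflection invariant and tends to zero in $H^1$, hence uniformly. By the barrier $\cosh^{-\sigma}r$ and Schauder estimates, it tends to zero in $C^{k,\gamma}_\sigma$ outside a fixed compact set. We conclude by (\ref{conf}) and Proposition \ref{inv}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{halfpmt}]
A smooth double $N$ has $\m_N(U)=2\m_W(U)$. So the inequality follows from Proposition \ref{double} and Theorem \ref{pmt}.

For the equality case we argue as in \cite{ABL,HJM}. By Lemma \ref{iso} there is $\tilde U=U+O(e^{(1-\tau)r})$ with $\Delta\tilde U=n\tilde U$ and $\d_\eta\tilde U=0$. It is proper, and positive by the maximum principle. Given a symmetric tensor $k$ and a function $\phi$, both compactly supported, solve (\ref{system}) for $g+tk$ with
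\[
f=\Rc_{g+tk}-(1-t\phi)\Rc_g,\qquad\bar f=H_{g+tk}-(1-t\phi)H_g.
\]
For small $|t|$ the resulting metric satisfies the energy conditions, and $v=O(t)$ in $C^{2,\gamma}_\tau$. By (\ref{mass}) and Green's formula, its mass in the direction $U$ is
\[
a\lim_{r\to\infty}\int_{S_r\cap D_V}(v\,\d_r\tilde U-\tilde U\d_rv)=-\int_W\tilde Uf-2\int_{\d W}\tilde U\bar f+O(t^2).
\]
This is nonnegative, so its linear term in $t$ vanishes. Taking $k=0$ gives $\Rc_g=0$ and $H_g=0$. Taking $\phi=0$ and integrating by parts gives
\[
\int_W\langle k,\nabla^2\tilde U-n\tilde Ug-\tilde U\Ric\rangle-\int_{\d W}\tilde U\langle k,A\rangle=0,
\]
where $A$ is the second fundamental form. Thus $A=0$ and $\nabla^2\tilde U=\tilde U(g+S)$, where $S=\Ric+(n-1)g$. The tensor $S$ has zero trace and divergence, and $S(\nabla\tilde U,\eta)=0$ by the Codazzi equation. Therefore
\begin{equation}\label{Sint}
\int_W\tilde U|S|^2=\lim_{r\to\infty}\int_{S_r\cap D_V}S(\nabla\tilde U,\d_r).
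\end{equation}

This limit is a multiple of the mass (compare \cite{LGM}). Indeed, let $G$ be the linearization at $b$, in the direction $h$, of $\Ric-\frac12(R+(n-1)(n-2))g$. Then $S=G+O(e^{-2\tau r})$, $\dv G=0$ and $\tr G=-\frac{n-2}2R'(h)$. Along $P_V$ the Codazzi equation gives $G(\eta,\cdot)=\dv_{P_V}B$ on tangent vectors, where $B$ is the linearization of $A-Hg$. Here $\tr B=-(n-2)H'(h)$, and $B=O(e^{-2\tau r})$ because $A=0$. We apply the divergence theorem to $G(\nabla U,\cdot)$ and to $B(\nabla U,\cdot)$. By (\ref{massbulk}), the limit in (\ref{Sint}) equals $-\frac{n-2}{2}\m_W(U)=0$.

So $S=0$, and the double of $W$ is a complete Einstein manifold carrying a positive solution of $\nabla^2\tilde U=\tilde Ug$ with a minimum point. By Tashiro's theorem (\cite{T}) the double is $\Hn$. The reflection is an isometry, so $W$ is a half-space.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proof}

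In proving (a) and (b) we may assume that $H_g>0$. Indeed, we can solve (\ref{system}) with $f=0$ and a small, negative, rapidly decaying $\bar f$, and then use Proposition \ref{inv}(b). We shall also use that a continuous function whose lower right Dini derivative is everywhere at least $c$ has all its difference quotients at least $c$.

\subsection{Monotonicity and positivity}

Let $V$ be admissible, and let $U$ be positive with $\langle U,U\rangle=-1$ and $\langle U,V\rangle=0$. Set
\begin{equation}\label{path}
V_t=\cosh t\,V+\sinh t\,U,\qquad t\leq0.
\end{equation}
For $t<0$ the potential $V_t$ is interior and $\dot V_t$ is positive. Take $\psi>0$ and a $\psi$-wedge $E$ for $V_t$. Proposition \ref{smooth} and Theorem \ref{halfpmt} give $\m_E(\dot V_t)\geq0$. By Propositions \ref{propvar} and \ref{inv}(a), $\bo^\psi_M(V_t)$ is nondecreasing on $(-\infty,0]$. Letting $\psi\to0$, the same holds for $\bo_M(V_t)$.

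Every half-space contained in $D_V$ at positive distance from $P_V$ is of the form $D_{V_t}$ for some $U$ and $t$. By continuity, $\bo_M(V')\leq\bo_M(V)$ whenever $D_{V'}\subset D_V$.

As $t\to-\infty$, the half-space $D_{V_t}$ leaves every compact set. It is then a competitor with $\alpha=0$, so $\bo_M(V_t)\geq I(V_t)$. On it we have $V_t\leq\sinh r$, and $\int_{P_{V_t}}e^{-2\tau r}\to0$. Hence $I(V_t)\to0$, and monotonicity gives $\bo_M(V)\geq0$. This proves (a).

\subsection{Convexity}

Let $U$ be as in (b). For an interval $K=[t_1,t_2]$, let $\mu_M(K)$ be the difference quotient of $t\mapsto\bo_M(V+tU)$ over $K$. For $\lambda\geq1$ consider the following assertion.
\begin{itemize}
\item[$(Q_\lambda)$] For all $V$ and $U$ as in (b), every $W$ as in Theorem \ref{halfpmt} with model $D_V$, and every $K\subset(-\infty,0]$, we have $\mu_W(K)\leq\lambda\,\m_W(U)$.
\end{itemize}

\begin{lemma}\label{slopes}
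Assume $(Q_\lambda)$. If $M$ is as in Theorem \ref{main} and $K$ lies to the left of $K'$, then $\mu_M(K)\leq\lambda\,\mu_M(K')$.
\end{lemma}

\begin{proof}
By continuity we may assume that $H_g>0$. Translating the whole family slightly into $D$, we may also assume that all the potentials involved are interior. Take $t\in K'$, $\psi>0$, and a $\psi$-wedge $E$ for $V+tU$. Let $W$ be given by Proposition \ref{smooth}, and work in a chart adapted to $E$.

Let $t'\leq t$ and let $G$ be a competitor in $M$ for $V+t'U$. Then $G\cap W$ is a competitor in $W$ for the same potential, and $G\cup W$ is a competitor for $V+tU$. The submodularity of perimeter and the minimality of $E$ give
\[
\alpha(G\cap W)\leq\alpha(G)+\alpha(W)-\alpha(G\cup W)\leq\alpha(G)+\e+\int_M\psi.
\]
Competitors in $W$ are competitors in $M$, so $\bo_M-\bo_W$ lies between $0$ and $2\e+2\int\psi$ at $V+t'U$. Applying $(Q_\lambda)$ to $W$ and letting $\e\to0$, we obtain
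\[
\lambda\,\m_E(U)\geq\mu_M(K)-\frac2{|K|}\int_M\psi.
\]
By Proposition \ref{propvar}, the right-hand side divided by $\lambda$ is a lower bound for the difference quotient of $\bo^\psi_M(V+tU)$ over $K'$. Let $\psi\to0$.
\end{proof}

By Proposition \ref{double}, it suffices to check $(Q_\lambda)$ when the double $N$ of $W$ is smooth and satisfies the energy conditions. Let $\iota$ be the reflection of $N$.

Take $t\leq0$. A competitor $G\subset N$ for $V+tU$ folds to the competitor $(G\cap W)\triangle\,\iota(G\setminus W)$ in $W$. Its perimeter, including the part on $\d W$, is at most that of $G$. Hence $\bo_N(V+tU)=\bo_W(V+tU)$.

Since $N$ has no boundary, passing to complements in (\ref{boost}) shows that $\bo_N(V')-\bo_N(-V')=\m_N(V')$. Moreover, $\iota$ fixes $U$ and changes the sign of $V$. Thus $\m_N(V)=0$ and
\[
\bo_N(V+tU)=\bo_N(-V+tU)=\bo_N(V-tU)+2t\,\m_W(U).
\]
For $K\subset(-\infty,0]$ it follows that
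\[
\mu_N(K)=\mu_W(K),\qquad\mu_N(-K)=2\m_W(U)-\mu_W(K).
\]
By (a) we have $\mu_N(-K)\geq0$, which is $(Q_2)$. If $(Q_\lambda)$ holds, Lemma \ref{slopes} applied to $N$ gives $\mu_W(K)\leq\lambda(2\m_W(U)-\mu_W(K))$, which is $(Q_{2\lambda/(1+\lambda)})$. The iterates of $\lambda\mapsto2\lambda/(1+\lambda)$ tend to $1$, so $(Q_1)$ holds. Lemma \ref{slopes} with $\lambda=1$ is (b).

\subsection{Rigidity}

Suppose that $\bo_M(V)=0$ and consider the path (\ref{path}). By (a), $\bo_M(V_t)=0$ for all $t\leq0$. Let $\mathcal T$ be the set of $t\leq0$ for which $V_t$ has a wedge isometric to a hyperbolic half-space. We must show that $0\in\mathcal T$.

\begin{lemma}\label{local}
Let $t<0$. Let $W\subset M$ be a smooth connected domain with minimal boundary which equals $D_{V_t}$ near infinity, in a chart as in Proposition \ref{inv}(c). If $W$ minimizes $\alpha$ among the competitors contained in it, then $t\in\mathcal T$.
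\end{lemma}

\begin{proof}
Applying (a) to the manifold $W$, we get
\[
0\leq\bo_W(V_t)=I(V_t)-2\alpha(W)\leq\bo_M(V_t)=0.
\]
So $W$ is a wedge in $M$. Proposition \ref{propvar} now gives $\m_W(\dot V_t)\leq0$, and Theorem \ref{halfpmt} applies.
\end{proof}

We produce such domains by repeating the construction of Proposition \ref{exist}, with $\psi=0$, using only competitors contained in a suitable region $M'$.

\smallskip
{\em Step 1: $\mathcal T$ contains all sufficiently negative $t$.} Write $V_t=\sinh s$ and take $M'=\{s\geq-1\}$. On $M'$ the tensor $h$ and its derivatives tend to zero uniformly as $t\to-\infty$, so the level sets of $s$ have mean curvature $(n-1)\tanh s+o(1)$. By (\ref{calib}), the minimizer $W$ agrees with $D_{V_t}$ outside $\{|s|\leq\delta_t\}$, where $\delta_t\to0$. As in Proposition \ref{exist}, $\d W$ is then a smooth minimal graph over all of $P_{V_t}$, with the required decay. Lemma \ref{local} applies.

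\smallskip
{\em Step 2: if $t_0\in\mathcal T$ is negative, then $\mathcal T$ contains all $t>t_0$ close to $t_0$.} Let $W_0$ be the hyperbolic wedge for $V_{t_0}$, and use a chart adapted to it. By the strong maximum principle, $\d W_0$ does not meet $\Sigma$. It is totally geodesic and $\Ric(\eta,\eta)=1-n$ along it. Hence there is $\delta>0$ such that the parallel hypersurface at distance $d\in[0,\delta]$ outside $W_0$ is embedded and has mean curvature $(n-1)d+O(d^2)\geq d$.

Let $G_t\supset W_0$ be a competitor for $V_t$ obtained by deforming $W_0$ as in the proof of Proposition \ref{propvar}. Its parallel hypersurfaces have mean curvature at least $d-o(1)$ as $t\to t_0$. On compact sets this follows from smooth convergence, and near infinity the mean curvature is $(n-1)\tanh d+O(e^{-\tau r})$. Take for $M'$ the $\delta$-neighborhood of $G_t$.

By (\ref{calib}) we may restrict to competitors in the $\delta_t$-neighborhood of $G_t$, where $\delta_t\to0$. We may also require them to contain $W_0$, since $\alpha(E\cup W_0)\leq\alpha(E)$ by submodularity and the minimality of $W_0$. The minimizer $W$ has both properties and is confined uniformly in $t$. So it agrees with $G_t$ outside a neighborhood of $\d G_t$ whose width tends to zero. Once more $\d W$ is a smooth minimal graph, now over $\d G_t$, and Lemma \ref{local} applies.

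\smallskip
{\em Step 3: $\mathcal T$ is closed.} Let $t_j\to t\leq0$, with hyperbolic wedges $W_j$. They are uniformly confined by Proposition \ref{exist}. So a subsequence converges, together with its perimeter measures, to a wedge $W$ for $V_t$. The boundaries are totally geodesic, hence the convergence is smooth and of multiplicity one on compact sets.

Each component of $W$ is therefore a pointed limit of hyperbolic half-spaces. It has nonempty boundary, so it is itself a half-space. In particular it contains arbitrarily large balls, and so it meets the connected set $\{f_\tau\geq\Lambda_0\}\subset W$. Thus $W$ is connected and $t\in\mathcal T$.

\smallskip
The three steps give $\mathcal T=(-\infty,0]$. This proves (c) and completes the proof of Theorem \ref{main}. \qed

\appendix
\section{The proof of Proposition \ref{smooth}}\label{app}

We smooth an inner parallel set of $E$, following an idea of Gromov (\cite{G}) and using partially convex functions as in \cite{Wu}. Represent $E$ so that $\d E$ is the support of its perimeter measure. Let $d$ be the distance to $\d E$ inside $E$, extended by zero. Fix $r_1$ so that $\d E$ is smooth and disjoint from $\Sigma$ outside $M_{r_1}$. All estimates below take place in $M_{r_1+5}$.

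\smallskip
{\em Step 1: support functions.} Let $d(x)>0$ and let $y\in\d E$ be a nearest point to $x$. If $y\notin\Sigma$, a tangent cone of $\d E$ at $y$ lies in a half-space and is therefore a hyperplane. So $\d E$ is smooth near $y$, with mean curvature $\psi$. If $y\in\Sigma$, we use $\Sigma$ instead. In both cases there is a smooth hypersurface through $y$ which misses the interior of $E$ and has mean curvature at least $2c$, for a uniform $c>0$.

Bend this hypersurface slightly away from $E$, keeping $y$ fixed, so that $x$ is not a focal point. The distance $\varphi$ to it is smooth near $x$, with $\varphi\geq d$ and $\varphi(x)=d(x)$. If $d(x)$ is small, the Riccati equation gives
\begin{equation}\label{ric}
\Delta\varphi(x)\leq-c,\qquad\nabla^2\varphi(x)\leq\frac{C}{d(x)}\,g.
\end{equation}

Fix a small $\delta>0$ and let $F=e^{-Ld}$. If $\delta/4<d(x)<4\delta$, then $e^{-L\varphi}$ touches $F$ from below at $x$, and its Hessian is $Le^{-L\varphi}(L\,d\varphi^2-\nabla^2\varphi)$. Recall that $\nabla\varphi$ lies in the kernel of $\nabla^2\varphi$. By (\ref{ric}), if $L$ is large in terms of $\delta$, any $n-1$ eigenvalues of $L\,d\varphi^2-\nabla^2\varphi$ have sum at least $c$. So at each such point $F$ has a lower support function whose gradient is bounded by $C_1$, whose Hessian is at least $-C_1g$, and whose Hessian has trace at least $c_1>0$ on every hyperplane.

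\smallskip
{\em Step 2: mollification.} Choose compactly supported vector fields $X_1,\dots,X_m$ which span the tangent spaces near $M_{r_1+5}$. For $z\in\mathbb R^m$ let $\Phi_z$ be the composition of their flows for times $z_1,\dots,z_m$. Let $F_\nu$ be the average of $F\circ\Phi_z$ against a smooth probability density supported in $\{|z|<\nu\}$. It is smooth for small $\nu$, since $z\mapsto\Phi_z(x)$ is a submersion.

The maps $\Phi_z$ are $C^2$-close to the identity. Write each Hessian of Step 1 as a nonnegative tensor minus $C_1g$. We then see that on $\{\delta/2\leq d\leq3\delta\}$ the functions $F\circ\Phi_z$ have support functions of the same kind, with constants $2C_1$ and $c_1/2$. In particular they are uniformly semiconvex. Fatou's lemma, applied to second differences along $n-1$ orthogonal geodesics, shows that $\nabla^2F_\nu$ has trace at least $c_1/2$ on every hyperplane there.

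Put $d_\nu=-L^{-1}\log F_\nu$. It follows that for regular values $\lambda\in(\delta,2\delta)$ the set $\{d_\nu\geq\lambda\}$ has boundary of positive mean curvature. As $\nu\to0$ we have $|\nabla d_\nu|\leq1+o(1)$ and $d_\nu\to d$ uniformly, and the convergence is smooth wherever $d$ is smooth.

\smallskip
{\em Step 3: gluing.} For small $\delta$, the function $d$ is smooth on $E\cap\{d\leq4\delta\}\setminus M_{r_1+1}$. Let $\tilde d$ interpolate, by a fixed cutoff, between $d_\nu$ on $M_{r_1+2}$ and $d$ outside $M_{r_1+3}$. Define
\[
E'=\{x\in E;\ \tilde d\geq\lambda\chi(r-r_1-3)\}.
\]
Outside $M_{r_1+4}$ this set equals $E$. On $M_{r_1+4}\setminus M_{r_1+2}$ its boundary is $C^2$-close to $\d E$ if first $\delta$ and then $\nu$ are small. Together with Step 2, this shows that $\d E'$ is smooth and has positive mean curvature for almost every $\lambda\in(\delta,2\delta)$.

It remains to estimate the area. The nearest points $y$ of Step 1 are points of density $1/2$ for $E$. By the Riccati equation, the normal exponential map from them has Jacobian at most $1$ along short minimizing segments. Hence, for $0<\lambda_1<\lambda_2\leq3\delta$,
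\[
\mathrm{vol}\big(\{\lambda_1\leq d\leq\lambda_2\}\cap M_{r_1+3}\big)\leq(\lambda_2-\lambda_1)\,|\d E\cap M_{r_1+3+C\delta}|.
\]
By the coarea formula for $\tilde d$, if first $\delta$ and then $\nu$ are small, some regular value $\lambda\in(\delta,2\delta)$ gives $\alpha(E')\leq\alpha(E)+\e$. We take for $W$ the unbounded component of $E'$. \qed

\begin{thebibliography}{LLOSV}

\bibitem[AM]{AM} S. Alexakis and R. Mazzeo, {\em Renormalized area and properly embedded minimal surfaces in hyperbolic 3-manifolds}, Comm. Math. Phys. 297 (2010).

\bibitem[ABL]{ABL} S. Almaraz, E. Barbosa and L. L. de Lima, {\em A positive mass theorem for asymptotically flat manifolds with a non-compact boundary}, Comm. Anal. Geom. 24 (2016).

\bibitem[AL]{AL} S. Almaraz and L. L. de Lima, {\em The mass of an asymptotically hyperbolic manifold with a non-compact boundary}, Ann. Henri Poincar\'e 21 (2020).

\bibitem[An]{An} M. Anderson, {\em Complete minimal varieties in hyperbolic space}, Invent. Math. 69 (1982).

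\bibitem[BCHM]{BCHM} D. Blanco, H. Casini, L.-Y. Hung and R. Myers, {\em Relative entropy and holography}, JHEP 08 (2013), 060.

\bibitem[BQ]{BQ} V. Bonini and J. Qing, {\em A positive mass theorem on asymptotically hyperbolic manifolds with corners along a hypersurface}, Ann. Henri Poincar\'e 9 (2008).

\bibitem[BCRS]{BCRS} R. Bousso, V. Chandrasekaran, P. Rath and A. Shahbazi-Moghaddam, {\em Gravity dual of Connes cocycle flow}, Phys. Rev. D 102 (2020).

\bibitem[BW]{BW} S. Brendle and Y. Wang, {\em A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem[Ca]{Ca} H. Casini, {\em Relative entropy and the Bekenstein bound}, Class. Quantum Grav. 25 (2008).

\bibitem[CF]{CF} F. Ceyhan and T. Faulkner, {\em Recovering the QNEC from the ANEC}, Comm. Math. Phys. 377 (2020).

\bibitem[CD]{CD} P. Chru\'sciel and E. Delay, {\em The hyperbolic positive energy theorem}, arXiv:1901.05263.

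\bibitem[CH]{CH} P. Chru\'sciel and M. Herzlich, {\em The mass of asymptotically hyperbolic Riemannian manifolds}, Pacific J. Math. 212 (2003).

\bibitem[DS]{DS} M. Dahl and A. Sakovich, {\em A density theorem for asymptotically hyperbolic initial data satisfying the dominant energy condition}, Pure Appl. Math. Q. 17 (2021).

\bibitem[EK]{EK} M. Eichmair and T. Koerber, {\em Doubling of asymptotically flat half-spaces and the Riemannian Penrose inequality}, Comm. Math. Phys. 400 (2023).

\bibitem[EW]{EW} N. Engelhardt and A. Wall, {\em Coarse graining holographic black holes}, JHEP 05 (2019), 160.

\bibitem[FW]{FW} S. Fischetti and T. Wiseman, {\em A bound on holographic entanglement entropy from inverse mean curvature flow}, Class. Quantum Grav. 34 (2017).

\bibitem[G]{G} M. Gromov, {\em Plateau-Stein manifolds}, Cent. Eur. J. Math. 12 (2014).

\bibitem[HKLZ]{HKLZ} S. Hirsch, M. Khuri, M. Lesourd and Y. Zhang, {\em The hyperboloidal and spacetime positive mass theorem in all dimensions}, arXiv:2604.24746.

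\bibitem[HJM]{HJM} L.-H. Huang, H. C. Jang and D. Martin, {\em Mass rigidity for hyperbolic manifolds}, Comm. Math. Phys. 376 (2020).

\bibitem[KL]{KL} J. Koeller and S. Leichenauer, {\em Holographic proof of the quantum null energy condition}, Phys. Rev. D 94 (2016).

\bibitem[LLOSV]{LLOSV} N. Lashkari, J. Lin, H. Ooguri, B. Stoica and M. Van Raamsdonk, {\em Gravitational positive energy theorems from information inequalities}, Prog. Theor. Exp. Phys. (2016), 12C109.

\bibitem[LV]{LV} N. Lashkari and M. Van Raamsdonk, {\em Canonical energy is quantum Fisher information}, JHEP 04 (2016), 153.

\bibitem[Li]{Li} C. Li, {\em Positive mass theorem with arbitrary ends and noncompact boundary}, arXiv:2608.22997.

\bibitem[LGM]{LGM} L. L. de Lima, F. Gir\~ao and A. Montalb\'an, {\em The mass in terms of Einstein and Newton}, Class. Quantum Grav. 36 (2019).

\bibitem[LMOS]{LMOS} J. Lin, M. Marcolli, H. Ooguri and B. Stoica, {\em Locality of gravitational systems from entanglement of conformal field theories}, Phys. Rev. Lett. 114 (2015).

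\bibitem[Mag]{Mag} F. Maggi, {\em Sets of finite perimeter and geometric variational problems}, Cambridge Univ. Press, 2012.

\bibitem[Mi]{Mi} P. Miao, {\em Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. 6 (2002).

\bibitem[RT]{RT} S. Ryu and T. Takayanagi, {\em Holographic derivation of entanglement entropy from AdS/CFT}, Phys. Rev. Lett. 96 (2006).

\bibitem[Si]{Si} L. Simon, {\em Lectures on geometric measure theory}, Australian National Univ., 1983.

\bibitem[T]{T} Y. Tashiro, {\em Complete Riemannian manifolds and some vector fields}, Trans. Amer. Math. Soc. 117 (1965).

\bibitem[Wal]{Wal} A. Wall, {\em Lower bound on the energy density in classical and quantum field theories}, Phys. Rev. Lett. 118 (2017).

\bibitem[Wan]{Wan} X. Wang, {\em The mass of asymptotically hyperbolic manifolds}, J. Differential Geom. 57 (2001).

\bibitem[Wu]{Wu} H. Wu, {\em Manifolds of partially positive curvature}, Indiana Univ. Math. J. 36 (1987).

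\end{thebibliography}

\end{document}
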